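# Categorification of ADE quantum groups at prime and prime-power roots of unity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Khovanov–Qi conjecture for every ADE diagram and every prime $p$: the $p$-DG Khovanov–Lauda–Rouquier algebras categorify the positive half of the small quantum group. We then categorify the whole small quantum group and Lusztig's divided-power form in the same generality. We also categorify the divided-power form at every root of unity of prime-power order.

## 1. Introduction

Crane and Frenkel [CF] asked for a categorification of quantum groups at roots of unity. Khovanov, Lauda, Mackaay and Stošić [KLMS] record this as an open problem. Khovanov [Kh] proposed to approach it through *$p$-DG algebras*: graded algebras over a field $\Bbbk$ of characteristic $p$, with a derivation $\partial$ of degree 2 such that $\partial^p=0$. Their compact derived categories $\mathcal D^c$ were developed by Qi [Qi].

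The best previous results known to me concern prime order and rank at most two.

* Khovanov and Qi [KQ] categorified the positive half of small quantum $\mathfrak{sl}_2$. They found a differential on all simply-laced Khovanov–Lauda–Rouquier (KLR) algebras $R(\nu)$, and conjectured that it categorifies the positive half of the small quantum group [KQ, §4].
* Elias and Qi categorified small quantum $\mathfrak{sl}_2$ [EQ1]. Using the thick calculus of [KLMS], they also categorified its divided-power form [EQ2].
* Stephens [St] treated the positive half of quantum $\mathfrak{sl}_3$.

Let $\mathfrak g$ be of type ADE. Let $U^+$ and $\dot U$ be Lusztig's $\mathbb Z[q^{\pm1}]$-forms of the positive half and of the modified quantum group. Put
$$\mathbb O_\ell=\mathbb Z[q^{\pm1}]/(1+q^2+\dots+q^{2\ell-2}).$$
The *small quantum groups* $u^+\subset U^+\otimes\mathbb O_p$ and $\dot u\subset\dot U\otimes\mathbb O_p$ are the subalgebras generated by the $E_i$, and by the $1_\lambda,E_i1_\lambda,F_i1_\lambda$, respectively. Let $\mathcal U$ be the Khovanov–Lauda–Rouquier 2-category. The Khovanov–Qi differential extends to $\mathcal U$ (§6).

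**Theorem A.** *For every ADE type and every prime $p$ there are isomorphisms of $\mathbb O_p$-algebras*

1. $\bigoplus_\nu K_0\,\mathcal D^c(R(\nu),\partial)\cong u^+$,
2. $K_0\,\mathcal D^c(\mathcal U,\partial)\cong\dot u$.

*If the divided powers are adjoined as objects, the two Grothendieck rings become $U^+\otimes\mathbb O_p$ and $\dot U\otimes\mathbb O_p$.*

The differential is part of an action of divided powers $\partial^{(n)}$. For $\ell=p^r$, let $H_r$ be the Hopf algebra spanned by the $\partial^{(n)}$ with $n<\ell$. Let $\mathcal T_\ell$ be the triangulated subcategory of the $H_r$-equivariant homotopy category of $\mathcal U$ generated by all products of the $E_i^{(n)}$ and $F_i^{(n)}$.

**Theorem B.** *For every ADE type and every prime power $\ell$, we have $K_0(\mathcal T_\ell)\cong\dot U\otimes\mathbb O_\ell$. There is a Verdier quotient $\mathcal C_\ell$ of $\mathcal T_\ell$ by a two-sided thick ideal such that*
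$$K_0(\mathcal C_\ell)\cong\dot U\otimes\mathbb Z[q^{\pm1}]/\Phi_\ell(q^2),$$
*where $\Phi_\ell$ is the cyclotomic polynomial. In both categories, $E_i^n1_\lambda$ and $F_i^n1_\lambda$ are zero objects exactly when $n\ge\ell$.*

To my knowledge, Theorem B is new for $r>1$ even for $\mathfrak{sl}_2$. Related higher operations on nilHecke algebras appear in [BC], and the cyclotomic rings themselves are categorified in [Kh, LQ].

We do not treat infinite or non-simply-laced types, other orders, or the coproduct. The categories in Theorem A are idempotent complete. This is not claimed in Theorem B.

**Method.** The earlier proofs use explicit decompositions into indecomposable objects. In higher rank and characteristic $p$ these objects are unknown, and need not give the canonical basis [Wi]. We use stratifying ideals instead. They are idempotent, hence stable under $\partial$. The difficulty is to show that they give exact sequences of $p$-DG derived categories. This follows from two facts: restriction twists the differential on only one tensor factor (Lemma 5), and suitably normalized root modules are untwisted over their endomorphism rings (Proposition 7).

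## 2. Homological tools

Everything is graded, and grading shifts are suppressed. "Generated by" always allows grading shifts. HOM denotes the space of maps of all degrees.

### 2.1. Divided-power actions

Let $\mathsf D$ be the divided-power Hopf algebra with basis $\partial^{(n)}$, of degree $2n$. An action on $M$ is a map
$$g=g_t=\sum_n t^n\partial^{(n)}:M\to M[[t]],\qquad g_0=1,\quad g_sg_t=g_{s+t}.$$
On tensor products $g$ acts by $g\otimes g$. We have $\mathsf D=\bigcup H_r$, and $H_1=\Bbbk[\partial]/\partial^p$. Unless stated otherwise, *equivariant* refers to $\mathsf D$.

Call a bounded-below $\mathsf D$-module *null* if it is free over every $H_r$. Null modules satisfy two-out-of-three in short exact sequences. They remain null after tensoring with any bounded-below module. Call $M$ *weakly null* if $M\otimes W$ is null for some finite-dimensional $W\neq0$. This property is stable under extensions and under the same tensor products.

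**Lemma 1.** *If $M$ is weakly null and $V$ is finite-dimensional, then $\operatorname{Ext}^*_{\mathsf D}(V,M)=0$.*

*Proof.* First let $M$ be null. Then $\operatorname{Ext}^{>0}_{H_r}(V,M)=0$. The $H_r$-socle of $M$ begins $2(p^r-1)$ degrees above the bottom of $M$, so degree-zero maps $V\to M$ vanish for large $r$. Apply the Milnor sequence to $V=\varinjlim\mathsf D\otimes_{H_r}V$.

In general, choose a surjection $V\otimes W^*\to V$. By induction on $n$, for all $V$ at once, it gives an injection $\operatorname{Ext}^n(V,M)\to\operatorname{Ext}^n(V,M\otimes W)=0$. ∎

Let $\mathsf D$ act on $\mathrm{Pol}_m=\Bbbk[z_1,\dots,z_m]$ by $g(z_a)=z_a/(1-tz_a)$. Let $S_m$ be the ring of symmetric polynomials, and $S_\infty$ the ring of symmetric functions. The *twist* $M(d_1,\dots,d_m)$ of an equivariant module multiplies $g$ by $\prod(1-tz_a)^{d_a}$. For $S_m$-modules, the twist $M(d)$ multiplies $g$ by $\mathbf u^d$, where $\mathbf u=\prod(1-tz_a)$.

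By Lucas' theorem, $\partial^{(n)}z^{1+jp^r}=z^{1+jp^r+n}$ for $n<p^r$. So $z\Bbbk[z]\cong\Bbbk[z](-1)$ is null. The polynomials of degree $<j$ form a submodule $V_j\subset\Bbbk[z](j-1)$. The standard monomial basis of $\mathrm{Pol}_m$ over $S_m$ gives
$$\mathrm{Pol}_m(m-1,\dots,1,0)=S_m\otimes W_m,\qquad W_m=V_m\otimes\dots\otimes V_1.\tag{1}$$
For $1\le j\le m$, the module $S_m(-j)\otimes W_m$ has a tensor factor $\Bbbk[z](-1)$. Hence
$$S_m(-j)\text{ is weakly null for }1\le j\le m.\tag{2}$$

### 2.2. Two derived categories

Our algebras $A$ carry a $\mathsf D$-action and are locally unital, with invariant distinguished idempotents. Each $eAe'$ is bounded below and finite-dimensional in each degree. Each algebra comes with a generating family $\mathcal P$ of finitely generated equivariant projective modules. For $S_m$ the family is $\{S_m\}$. Quotients and tensor products inherit families.

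We use two theories. The second is needed only for Theorem B.

* **Theory $(p)$.** An $H_1$-equivariant module $M$ is *acyclic* if $\mathrm{HOM}(P,M)$ is $H_1$-free for all $P\in\mathcal P$. Let $\mathcal D$ be the homotopy category modulo acyclic modules. This is the derived category [Qi] of the $p$-DG category with objects $\mathcal P$. Write $\langle\mathcal X\rangle$ for the localizing subcategory generated by $\mathcal X$.
* **Theory $(\infty)$.** Let $\mathcal D$ be the ordinary derived category of equivariant modules. A module $M$ is *acyclic* if every $\mathrm{HOM}(P,M)$ is weakly null. Write $\langle\mathcal X\rangle$ for the triangulated subcategory generated by $\mathcal X$ and the acyclic modules.

In both theories, let $\operatorname{Perf}(A)$ be the thick subcategory generated by $\mathcal P$, and let $K(A)$ be its Grothendieck group. In theory $(p)$, $\operatorname{Perf}=\mathcal D^c$ by [Qi]. Short exact sequences give triangles, and
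$$\operatorname{Hom}_{\mathcal D(A)}(P,M[n])=\operatorname{Hom}_{\mathcal D(\Bbbk)}(\Bbbk,\mathrm{HOM}(P,M)[n]).$$
This holds for $P\in\mathcal P$, and for equivariant summands of $P\otimes V$ with $\dim V<\infty$. In particular, perfect objects have no nonzero maps to acyclic modules (Lemma 1).

Let $K_0(A)$ be the ordinary Grothendieck group of projective modules. In theory $(\infty)$, forgetting the action gives a map $\chi:K(A)\to K_0(A)$.

For finite $r$, let $\underline{\mathcal E}_r(A)$ be the homotopy category of $H_r$-equivariant modules that are finitely generated projective over $A$. It is idempotent complete, because idempotents lift in finite-dimensional algebras. So $\underline{\mathcal E}_1(A)$ contains $\operatorname{Perf}(A)$ of theory $(p)$. All our algebras will satisfy:

**(E)** Every simple module is absolutely simple and has an equivariant structure.

The coordinates of $[P]\in K_0(A)$ are then given by the graded dimensions of the spaces $\mathrm{HOM}(P,L)$, for $L$ simple. These spaces are $H_r$-free when $P$ is contractible. Forgetting the action therefore defines
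$$\chi:K_0(\underline{\mathcal E}_r(A))\to K_0(A)\otimes\mathbb O_{p^r},$$
and hence a map $\chi$ on $K(A)$ in theory $(p)$. The isomorphisms in Theorems A and B are these forgetful maps, so they are multiplicative.

### 2.3. Localization

Let $\mathcal X$ be a family of finitely generated equivariant projectives. Let $J\subset A$ be its trace ideal, and let $B$ be its opposite endomorphism algebra, with the family given by $\mathcal X$. There is a split exact sequence
$$0\to K_0(B)\to K_0(A)\to K_0(A/J)\to0.\tag{3}$$
If $B$ and $A/J$ satisfy (E), so does $A$. Indeed, the simple $A$-module corresponding to a simple $B$-module $L$ is the quotient of $\mathcal X\otimes_BL$ by the submodule annihilated by $J$, and that submodule is $\mathsf D$-stable.

**Lemma 2.** *Suppose that each member of $\mathcal X$ is an equivariant summand of some $P\otimes V$, with $P\in\mathcal P$ and $\dim V<\infty$. Suppose also that $JP\in\langle\mathcal X\rangle$ for all $P\in\mathcal P$. Then*
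$$K(B)\to K(A)\to K(A/J)$$
*is exact. If $\chi$ is injective for $B$ and $A/J$, it is injective for $A$. The hypotheses persist after tensoring with another algebra.*

*Proof.* Let $\mathcal B\simeq\operatorname{Perf}(B)$ be the thick subcategory generated by $\mathcal X$. We claim that in $\mathcal D/\mathcal B$ every map from a perfect object $T$ to $M\in\langle\mathcal X\rangle$ is zero. Such a map is a roof $T\leftarrow T'\to M$ with $T'$ perfect. In theory $(p)$, the map $T'\to M$ factors through $\mathcal B$ by compactness. In theory $(\infty)$, it suffices to treat $M\in\mathcal X$ and $M$ acyclic, and both cases are clear.

Put $\bar P=P/JP$. This is right orthogonal to $\mathcal B$, so for $P,P'\in\mathcal P$,
$$\operatorname{Hom}_{\mathcal D/\mathcal B}(P',P[n])=\operatorname{Hom}_{\mathcal D}(P',\bar P[n])=\operatorname{Hom}_{\mathcal D(A/J)}(\bar P',\bar P[n]).$$
Thus $\operatorname{Perf}(A)/\mathcal B$ is a dense subcategory of $\operatorname{Perf}(A/J)$. A dense inclusion is injective on $K_0$ [Th], which proves exactness. Injectivity of $\chi$ follows by comparison with (3). The last assertion holds because external tensor product is exact and preserves sums and acyclic modules. ∎

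### 2.4. Symmetric polynomials

We use the following result of Elias and Qi [EQ2, §2]. For $m\le\infty$, the inclusion
$$\Bbbk[\,e_{jp}^{\,p}:0<jp\le m\,]\subset S_m\tag{4}$$
is a $p$-DG quasi-isomorphism, where the subring has zero differential. The case $m=\infty$ follows from finite $m$ degree by degree.

**Lemma 3.** *Let $C$ be a finite tensor product of rings $S_m$, with $m=\infty$ allowed in theory $(p)$. Then $\chi$ is an isomorphism for $C$.*

*Proof.* It suffices to show that $[C]$ generates $K(C)$.

In theory $(p)$, use (4) to replace $C$ by a polynomial ring $C'$ with zero differential. A perfect object is represented by a finite free module $M$, defined over finitely many variables. Each $\partial^jM/\partial^{j+1}M$ has zero differential and a finite free resolution. So $M$ lies in the triangulated hull of $C'$.

In theory $(\infty)$, the augmentation ideal of $S_m$ is filtered by the modules $\ker(S_j\to S_{j-1})\cong S_j(-1)$. So $C/\Bbbk$ is weakly null by (2), and $\operatorname{Perf}(C)\simeq\operatorname{Perf}(\Bbbk)$. The latter consists of the complexes with finite-dimensional total cohomology, and its Grothendieck group is generated by $[\Bbbk]$. ∎

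Call an equivariant $S_m$-module $U$ *rational* if every $v\in U$ satisfies $\mathbf u^dg(v)\in U[t]$ for some $d$.

**Lemma 4.** *For $m<\infty$, every finitely generated rational $S_m$-module $U$ lies in $\langle S_m\rangle$.*

*Proof.* In theory $(p)$, $\langle S_m\rangle$ is the whole category. Consider theory $(\infty)$.

The span $\mathsf V$ of $e_0,\dots,e_m$ is a $\mathsf D$-submodule of $S_m(1)$. Let $\tilde S=\operatorname{Sym}\mathsf V$, with its additional grading by polynomial degree. Dehomogenization at $e_0$ is an exact functor on equivariant modules. It sends the shifts of $\tilde S$ to the modules $S_m(d)$.

For large $d$, a finite generating set of $U$ lies in a finite-dimensional $\mathsf D$-submodule $U_0\subset U(d)$. Then $U$ is the dehomogenization of $\bigoplus_j\mathsf V^jU_0\subset\bigoplus_jU(d+j)$. Resolve this $\tilde S$-module by modules $\tilde S\otimes V$ with $\dim V<\infty$. By Hilbert's theorem some syzygy is free. A free equivariant module is filtered by modules $\tilde S\otimes V$, according to the polynomial degree of its generators. So $U$ lies in the triangulated hull of the $S_m(d)$.

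The Koszul complex of $\mathsf V$ becomes exact after dehomogenization. Hence $S_m,S_m(-1),\dots,S_m(-m)$ already generate this hull. Apply (2). ∎

## 3. The action on KLR algebras

Orient the Dynkin diagram. Let $\epsilon_{ij}$ be $1$ if $i=j$, $-1$ if $i\to j$, and $0$ otherwise. The KLR algebra $R(\nu)$ [KL1, Ro] has generators $e(\mathbf i),x_a,\psi_a$ and acts faithfully on $\bigoplus_{\mathbf i}\Bbbk[x_1,\dots,x_n]e(\mathbf i)$. The element $\psi_ae(\mathbf i)$ acts by

* $(x_a-x_{a+1})^{-1}(1-s_a)$ if $i_a=i_{a+1}$,
* $(x_a-x_{a+1})s_a$ if $i_a\to i_{a+1}$,
* $s_a$ otherwise.

Put $u_a=1-tx_a$. Define an action on this representation by
$$g(f\,e(\mathbf i))=f(x_1/u_1,\dots,x_n/u_n)\prod_{a<b}u_a^{\epsilon_{i_ai_b}}\,e(\mathbf i).$$
Conjugation by $g$ gives an action on $R(\nu)$. It fixes the $e(\mathbf i)$, and
$$g(x_a)=x_a/u_a,\qquad g(\psi_ae(\mathbf i))=\begin{cases}u_a\psi_au_{a+1}e(\mathbf i)&i_a=i_{a+1},\\ u_a^{\,i_a\cdot i_{a+1}}\psi_ae(\mathbf i)&i_a\ne i_{a+1}.\end{cases}\tag{5}$$
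Its first-order term is the differential $\partial_1$ of [KQ]. The formulas are local, so the induction product $\circ$ and restriction preserve equivariance.

Let $P_i^{(n)}=\mathrm{Pol}_n(n-1,\dots,0)$ be the polynomial representation of the nilHecke algebra $R(n\alpha_i)$. By (1),
$$R(n\alpha_i)\cong P_i^{(n)}\otimes W_n^*.\tag{6}$$
A *thick word* $\mathbf i$ labels a product $P_{\mathbf i}=P_{i_1}^{(n_1)}\circ\dots\circ P_{i_s}^{(n_s)}$. It is *thin* if all $n_a=1$. The family $\mathcal P$ will consist either of the thin words, which gives $\mathcal D^c(R(\nu),\partial)$, or of all thick words. The latter is what we mean by adjoining divided powers, as in [EQ2]. In theory $(\infty)$ we use only thick words. By [KL1], $\bigoplus K_0(R(\nu))=U^+$, and the thick words span it.

**Equivariant Mackey filtration.** For $\mu$ in the root lattice, let $N^{[\mu]}$ be $N$ with $g$ multiplied by the central element $\sum_{\mathbf i}\prod_au_a^{i_a\cdot\mu}e(\mathbf i)$.

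By (5), up to terms with fewer crossings, $g$ multiplies a crossing diagram by one factor $u^{i\cdot j}$ for each crossing of colours $i,j$. The factor sits on the strand that moves left as one reads upward. Hence the Mackey filtration [BKM, §2.2] of $\operatorname{Res}(M\circ N)$ is equivariant. Sections $M_1\boxtimes M_2$ of $\operatorname{Res}M$ and $N_1\boxtimes N_2$ of $\operatorname{Res}N$ contribute the section
$$(M_1\circ N_1^{[\operatorname{wt}M_2]})\boxtimes(M_2\circ N_2).\tag{7}$$
For right modules the twist falls on $M_2$ instead.

**Lemma 5.** *Below, $T$ denotes a product of integer twists of modules $P_i^{(n)}$. All filtrations are finite and equivariant, and $\mathbf j$ is thin if $\mathbf i$ is thin.*

(a) *$\operatorname{Res}P_{\mathbf i}$ has a filtration with sections $T\boxtimes P_{\mathbf j}$.*

(b) *$\mathrm{HOM}(P_{\mathbf i},M\circ N)$ has a filtration with sections $\mathrm{HOM}(P_{\mathbf j},M)\otimes\mathrm{HOM}(T,N)$.*

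*Proof.* Write $P^\vee=\mathrm{HOM}(P,R)$. The right module $P^{(n)\vee}=\mathrm{HOM}_{S_n}(P^{(n)},S_n)$ is generated over $\mathrm{Pol}_n$ by the longest divided difference. The untwisted action multiplies that operator by $\mathbf u^{n-1}$, so $P^{(n)\vee}=\mathrm{Pol}_n(0,1,\dots,n-1)$. Therefore
$$\operatorname{Res}_{a,b}P^{(a+b)}=P^{(a)}(b)\boxtimes P^{(b)},\qquad \operatorname{Res}_{a,b}P^{(a+b)\vee}=P^{(a)\vee}\boxtimes P^{(b)\vee}(a).\tag{8}$$
The first formula and (7) give (a). The second formula and the right-module form of (7) filter $\operatorname{Res}P_{\mathbf i}^\vee$ by projective modules $P_{\mathbf j}^\vee\boxtimes T^\vee$. Tensoring with $M\boxtimes N$ gives (b). ∎

Call an equivariant $R(\nu)$-module $M$ *null* if $\mathrm{HOM}(P_{\mathbf i},M)$ is null for all thick words $\mathbf i$. By Lemma 5(b),
$$M\text{ null and }N\text{ bounded below}\ \Longrightarrow\ M\circ N\text{ null}.\tag{9}$$

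## 4. Root modules

Fix a convex order $\beta_1\succ\dots\succ\beta_K$ on the positive roots. We recall results of McNamara [Mc] and Brundan–Kleshchev–McNamara [BKM, §§2–4]. They hold over any field.

**(S1)** Each positive root $\beta$ has a cuspidal simple module $L_\beta$. If $\operatorname{Res}_{\gamma,\beta-\gamma}L_\beta\ne0$, then $\gamma$ is a sum of roots $\preceq\beta$. The only expression of $m\beta$ as a sum of positive roots $\preceq\beta$ is $\beta+\dots+\beta$.

**(S2)** The root module $\Delta_\beta$ is the projective cover of $L_\beta$ among modules whose simple subquotients are all $L_\beta$. Its graded dimension is $\dim_qL_\beta/(1-q^2)$, and its endomorphism ring is $\Bbbk[z]$.

**(S3)** The endomorphism ring of $\Delta_\beta^{\circ m}$ is the nilHecke algebra in $z_1,\dots,z_m$, with crossings acting on adjacent factors. Thus $\Delta_\beta^{\circ m}=\mathrm{Pol}_m\otimes_{S_m}\Delta_\beta^{(m)}$. The module $\Delta_\beta^{(m)}$ is finite free over its endomorphism ring $S_m$. Its fibre at zero is the simple module $L_\beta^{\circ m}$, and $\operatorname{Ext}^{>0}(\Delta_\beta^{(m)},L_\beta^{\circ m})=0$.

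**(S4)** Every nonsimple positive root is $\alpha=\beta+\gamma$, with $\beta\succ\alpha\succ\gamma$ and $\beta\cdot\gamma=-1$, such that there is an exact sequence
$$0\to\Delta_\beta\circ\Delta_\gamma\to\Delta_\gamma\circ\Delta_\beta\to\Delta_\alpha\to0.$$

**(S5)** For a Kostant partition $\pi=(m_1,\dots,m_K)$, put $\Delta_\pi=\Delta_{\beta_1}^{(m_1)}\circ\dots\circ\Delta_{\beta_K}^{(m_K)}$. The heads $L_\pi$ of these modules are all the simple modules. The simple subquotients of $\Delta_\pi$ are $L_\sigma$ with $\sigma\le\pi$ lexicographically. Every finitely generated projective module has a finite filtration by modules $\Delta_\pi$, with larger $\pi$ lower down.

We also use the affinization $L_\beta[z]$ of Kang–Kashiwara–Kim [KKK], on which $x_a$ acts as $x_a+z$. A central polynomial $f(x)$ acts on it as $f(z,\dots,z)$, since central elements of positive degree kill $L_\beta$. Some coefficient of $\beta$ is prime to $p$, so $z$ itself is the action of a central element. Hence $L_\beta[z]$ has head $L_\beta$, and $L_\beta[z]\cong\Delta_\beta$ by (S2). It follows that, for any equivariant structure on $\Delta_\beta$,
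$$g(z)=z/(1-tz),\qquad \Delta_\beta^{[\mu]}=\Delta_\beta(\beta\cdot\mu).\tag{10}$$

**Lemma 6.** *Every $\Delta_\alpha$ has an equivariant structure for which $\Delta_\alpha(-1)$ is null.*

*Proof.* For a simple root take $\Bbbk[x]$. Otherwise use (S4) and induction on height.

By (S1), $\operatorname{Res}_{\beta,\gamma}$ kills $\Delta_\alpha$ and sends $\Delta_\beta\circ\Delta_\gamma$ to $\Delta_\beta\boxtimes\Delta_\gamma$. So the injection in (S4) is the counit $\operatorname{Ind}\operatorname{Res}\to\mathrm{id}$. By graded dimension, $\operatorname{Res}_{\beta,\gamma}(\Delta_\gamma\circ\Delta_\beta)$ consists of the single Mackey section that exchanges the two factors. By (7) and (10), the counit is an equivariant injection
$$\Delta_\beta(-1)\circ\Delta_\gamma(-1)\to\Delta_\gamma(-1)\circ\Delta_\beta.$$
Both modules are null by (9), so the cokernel is null. Define $\Delta_\alpha(-1)$ to be this cokernel. ∎

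**Proposition 7.** *The module $\Delta_\beta^{(m)}$ has an equivariant structure with the following properties.*

(a) *For each thick word $\mathbf i$ of weight $m\beta$ there is a finite-dimensional $\mathsf D$-module $V_{\mathbf i}$ and an isomorphism of equivariant $S_m$-modules*
$$\mathrm{HOM}(P_{\mathbf i},\Delta_\beta^{(m)})\cong S_m\otimes V_{\mathbf i}.$$

(b) *Some $V_{\mathbf i}$ has dimension prime to $p$. If $m<p$, this $\mathbf i$ can be chosen thin.*

(c) *If $m\ge p$ and $\mathbf i$ is thin, then $V_{\mathbf i}$ is $H_1$-free.*

*Proof.* Write $\Delta=\Delta_\beta$. We first show that the transposition $s$ in the nilHecke algebra $\mathrm{END}(\Delta(d)\circ\Delta(d-1))$ is invariant.

The element $g(s)s$ commutes with $z_1,z_2$, so $g(s)=cs$ with $c\in\mathrm{Pol}_2[[t]]$. By (S1), $\operatorname{Res}_{\beta,\beta}(\Delta(d)\circ\Delta(d-1))$ has two Mackey sections. By (7) and (10), the upper one is $\Delta(d+1)\boxtimes\Delta(d)$. Hence the endomorphism ring modulo $\mathrm{Pol}_2$ is $\mathrm{Pol}_2(1,1)$. The image of $s$ there is a nonzero scalar multiple of $z_1-z_2$, which is invariant in this twist. So $c=1$.

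The symmetric group $\mathfrak S_m$ therefore acts by equivariant maps on
$$Y=\Delta\circ\Delta(-1)\circ\dots\circ\Delta(1-m).$$
By (S3), $Y^{\mathfrak S_m}=\Delta^{(m)}$. This gives the equivariant structure, and $Y=\mathrm{Pol}_m\otimes_{S_m}\Delta^{(m)}$ equivariantly.

(a) Let $M=\mathrm{HOM}(P_{\mathbf i},\Delta^{(m)})$, a finite free $S_m$-module. Let $V$ be its fibre at zero, and put $\tilde M=\mathrm{Pol}_m\otimes_{S_m}M$. The kernel of $\tilde M\to V$ is filtered by the modules $I_a\otimes_{S_m}M$, where
$$I_a=(z_1,\dots,z_a)/(z_1,\dots,z_{a-1}).$$
Exchanging $z_1$ and $z_a$ does not change $I_a$ as an equivariant $S_m$-module. It identifies $I_a\otimes_{S_m}\Delta^{(m)}$ with $z\Delta\circ N$, where $N$ is a product of twists of $\Delta$ and of $\Delta/z\Delta$. This module is null by Lemma 6 and (9).

By Lemma 1, $\tilde M\to V$ has a *unique* $\mathsf D$-linear section. By uniqueness the section is $\mathfrak S_m$-invariant, so it lands in $\tilde M^{\mathfrak S_m}=M$. The resulting map $S_m\otimes V\to M$ is an isomorphism by Nakayama's lemma.

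(b) We have $V_{\mathbf i}=\mathrm{HOM}(P_{\mathbf i},L_\beta^{\circ m})$. The thick words span $K_0$, so the dimensions of these spaces have greatest common divisor 1. By (S4), $[\Delta^{\circ m}]$ is a $\mathbb Z[q^{\pm1}]$-combination of thin words. By (S3), its Euler pairing with $L_\beta^{\circ m}$ at $q=1$ is $m!$. This proves the second claim.

(c) Put $\hat H(M)=\ker\partial/\operatorname{im}\partial^{p-1}$. The module $M=e(\mathbf i)\Delta^{(m)}$ is finitely generated over $\Bbbk[x_1^p,\dots,x_n^p]$. If $\partial v=0$, then $x_a^pv=-\partial^{p-1}(x_av)$. So $\hat H(M)$ is finite-dimensional. On the other hand, (a) and (4) give
$$\hat H(M)=\Bbbk[e_p^p,\dots]\otimes\hat H(V_{\mathbf i}).$$
The first factor is infinite-dimensional when $m\ge p$. Hence $\hat H(V_{\mathbf i})=0$, which means that $V_{\mathbf i}$ is free. ∎

## 5. The positive half

Let $R_k(\nu)$ be the quotient of $R(\nu)$ whose modules are those with simple subquotients among the $L_\pi$ with $m_1=\dots=m_{k-1}=0$. Define $R_{k,m}(\nu)$ by requiring also $m_k\le m$. These are quotients by idempotent ideals. Such ideals are $\mathsf D$-stable, by the Leibniz rule and induction on the order of the divided power.

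We have $R_1=R$, $R_{k,-1}=0$, and $R_{k,m}(\nu)=R_k(\nu)$ for large $m$. The algebra $R_{K+1}(\nu)$ is $\Bbbk$ for $\nu=0$ and is zero otherwise.

Fix $k$ and $m$. Put $\beta=\beta_k$ and
$$A=R_{k,m}(\nu),\qquad J=\ker(A\to R_{k,m-1}(\nu)),\qquad A_0=R_k(m\beta),\qquad A'=R_{k+1}(\nu-m\beta).$$
A bar denotes the image of a projective module over the relevant quotient algebra. By (S1) and (S3), $\Delta^{(m)}=\Delta_\beta^{(m)}$ is the only indecomposable projective $A_0$-module. We need three facts about the underlying algebras.

**(i)** By (S1) and the Mackey filtration, for $\pi=(0,\dots,0,m_k,\pi')$ the module $\operatorname{Res}_{m\beta,\nu-m\beta}\Delta_\pi$ is zero if $m_k<m$, and is $\Delta^{(m)}\boxtimes\Delta_{\pi'}$ if $m_k=m$. Together with (S5), this shows that Ind and Res give an adjunction between $A_0\otimes A'$-modules and $A$-modules, with $\operatorname{Res}\operatorname{Ind}=\mathrm{id}$. Consequently $\overline{P\circ P'}=\bar P\circ\bar P'$. The modules
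$$X_{\mathbf j}=\Delta^{(m)}\circ\bar P_{\mathbf j}$$
are projective over $A$. Their trace ideal is $J$, and their algebra $B$ is $S_m\otimes A'$ with its family of words, up to equivariant Morita equivalence.

**(ii)** If $Q$ is a projective $A$-module, the counit $\operatorname{Ind}\operatorname{Res}Q\to JQ$ is an isomorphism. Indeed, by (S5), $JQ$ is filtered by the $\Delta_\pi$ with $m_k=m$, and $Q/JQ$ by those with $m_k<m$. Both functors are exact, so (i) applies.

**(iii)** If $P$ is a projective $R(\nu)$-module, then $\operatorname{Res}\bar P$ is the largest $A_0\otimes A'$-module quotient of $\operatorname{Res}P$. To see this, recall that coinduction and induction of a simple module have the same composition factors up to shift [LV, §2]. So the projective cover of a simple module not allowed in $A$ restricts to a module with no simple $A_0\otimes A'$-quotient. The kernel of $P\to\bar P$ is a quotient of a sum of such projective covers.

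**Proposition 8.** *For thick words, and for thin words when $m<p$, the family $\mathcal X=\{X_{\mathbf j}\}$ satisfies the hypotheses of Lemma 2. For thin words and $m\ge p$, the map $A\to A/J$ is a $p$-DG quasi-isomorphism.*

*Proof.* For $\mathbf i$ of weight $m\beta$, dualizing Proposition 7(a) over $S_m$ gives $\bar P_{\mathbf i}\cong\Delta^{(m)}\otimes V_{\mathbf i}^*$. So $\bar P_{\mathbf i\mathbf j}\cong X_{\mathbf j}\otimes V_{\mathbf i}^*$ by (i). Choose $\mathbf i$ as in Proposition 7(b). Then $\Bbbk$ is a summand of $V_{\mathbf i}^*\otimes V_{\mathbf i}$, so $X_{\mathbf j}$ is an equivariant summand of $\bar P_{\mathbf i\mathbf j}\otimes V_{\mathbf i}$. This is the first hypothesis.

For an equivariant $S_m$-module $U$, put
$$\Psi_{\mathbf j}(U)=(\Delta^{(m)}\otimes_{S_m}U)\circ\bar P_{\mathbf j}.$$
This functor is exact, preserves sums, and sends $S_m$ to $X_{\mathbf j}$. By Lemma 5(b) and Proposition 7(a), each $\mathrm{HOM}(P_{\mathbf h},\Psi_{\mathbf j}(U))$ has a finite filtration with sections
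$$V_{\mathbf i}\otimes U\otimes\mathrm{HOM}(T,\bar P_{\mathbf j}).\tag{11}$$
These are tensor products over $\Bbbk$. Hence $\Psi_{\mathbf j}$ preserves acyclic modules, and so carries $\langle S_m\rangle$ into $\langle\mathcal X\rangle$.

The filtration in Lemma 5(a) splits after forgetting the action. So by (ii) and (iii), $J\bar P_{\mathbf h}$ has a finite equivariant filtration with sections
$$\bar T\circ\bar P_{\mathbf j}=\Psi_{\mathbf j}(U),\qquad U=\mathrm{HOM}(\Delta^{(m)},\bar T).$$

We check that these $U$ are rational. Define rationality for $R$-modules using the central element $\prod u_a$. It holds for $R$ by (5). It is preserved by integer twists, induction, subquotients, and HOM between finitely generated modules. Our modules were built by these operations, and $\prod u_a$ acts on $\Delta^{(m)}$ as a power of $\mathbf u$. Lemma 4 now gives $J\bar P_{\mathbf h}\in\langle\mathcal X\rangle$.

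Finally, take thin words and $m\ge p$. Then (11) is $H_1$-free for every $U$, by Proposition 7(c). So every $J\bar P_{\mathbf h}$ is acyclic. ∎

Call a Kostant partition *restricted* if all $m_k<p$. Let $\rho(\nu)$ be the number of restricted partitions of $\nu$.

**Corollary 9.** *Let $A=R(\nu_1)\otimes\dots\otimes R(\nu_s)\otimes C$, with $C$ as in Lemma 3. Then $A$ satisfies* (E), *and $\chi$ is injective on $K(A)$. For thin words,*
$$\operatorname{rank}_{\mathbb Z}K(A)\le\rho(\nu_1)\cdots\rho(\nu_s)\operatorname{rank}_{\mathbb Z}\mathbb O_p.$$

*Proof.* Apply §2.3 and Proposition 8 to the quotients $R_{k,m}$ of one tensor factor $R_k(\nu)$. This reduces the assertions to the algebras in which that factor is replaced by $S_m\otimes R_{k+1}(\nu-m\beta_k)$. For thin words, the steps with $m\ge p$ do not change $K$, and preserve injectivity of $\chi$ by (3). Repeating the reduction ends at the algebras of Lemma 3, one for each tuple of partitions. For thin words only restricted partitions contribute to $K$. ∎

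*Proof of Theorem A for the positive half.* The map $\chi$ is injective by Corollary 9. For thick words it is surjective, because they span $U^+$. The same argument in theory $(\infty)$ gives
$$\bigoplus_\nu K(R(\nu))\cong U^+\qquad\text{in theory }(\infty).\tag{12}$$

For thin words, let $\mathsf L$ be the $\mathbb O_p$-span of the PBW basis elements $[\Delta_\pi]$ with $\pi$ restricted. It is a direct summand of $U^+\otimes\mathbb O_p$. Root vectors are iterated $q$-commutators by (S4), and $[m]!$ is a unit in $\mathbb O_p$ for $m<p$. Hence
$$\mathsf L\subset u^+\subset\operatorname{im}\chi.$$
In each weight, Corollary 9 bounds the rank of $\operatorname{im}\chi$ by that of $\mathsf L$. The quotient $\operatorname{im}\chi/\mathsf L$ is torsion-free, so it is zero. ∎

## 6. The whole quantum group

### 6.1. The action on $\mathcal U$

We use Rouquier's presentation of $\mathcal U$ [Ro]. It agrees with that of Khovanov and Lauda [KL3] by Brundan's theorem [Br]. Its generators are a KLR action on products of the $E_i$, together with a unit $\eta:1_\mu\to F_iE_i1_\mu$ and a counit $\varepsilon:E_i1_\mu F_i\to1_{\mu+\alpha_i}$ satisfying the zigzag identities. Certain matrices of 2-morphisms are then inverted. These include the sideways crossings $\sigma:E_jF_i\to F_iE_j$ for $i\neq j$.

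We use the basis theorem [We, Du], conjectured in [KL3]. The ring $\Lambda=\mathrm{END}(1_\lambda)$ is a polynomial ring in the bubbles $b_{i,k}$, $k\ge1$. The space of 2-morphisms between two thin words in the $E_i,F_i$ is free over $\Lambda$. A basis is given by one reduced diagram for each matching of the endpoints, with any number of dots at a chosen place on each strand. By [KL3], it follows that the ordinary Grothendieck ring is $\dot U$.

Write the KLR action as a monoidal functor $P\mapsto E_P$ on projective modules. Let $g$ act on its 2-morphisms as it acts on $\mathrm{HOM}(P,P')$. For the crossing $\tau:E_iE_j\to E_jE_i$, this gives $g(\tau)=\tau u_1^{i\cdot j}$ if $i\ne j$, and $g(\tau)=u_2\tau u_1$ if $i=j$. With $u=1-tx$ on the $E_i$ strand, set
$$g(\eta)=u^{-\langle i,\mu\rangle-1}\eta,\qquad g(\varepsilon)=\varepsilon\,u^{\langle i,\mu\rangle+1}.\tag{13}$$
The zigzag identities are preserved. The inverted matrices stay invertible, since they are invertible modulo $t$. The law $g_sg_t=g_{s+t}$ holds on generators. So $\mathsf D$ acts on $\mathcal U$, and the same formulas work over $\mathbb Z$.

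By (13), the mate $\tau^*$ satisfies $g(\tau^*)=(u_1^{i\cdot j}\tau)^*$ if $i\ne j$, and $g(\tau^*)=(u_1\tau u_2)^*$ if $i=j$. Compose mates with the KLR anti-automorphism fixing the generators. The result is an equivariant functor $P\mapsto F_P$, with $F_{P\circ P'}=F_{P'}F_P$.

We regard each Hom category of $\mathcal U$ as a locally unital algebra, and 1-morphisms as projective modules. The two functors define the equivariant divided powers $E_i^{(a)}$ and $F_i^{(a)}$.

**Lemma 10.** *As a $p$-DG algebra, $\Lambda$ is a tensor product of copies of $S_\infty$.*

*Proof* (compare [EQ1]). It suffices to treat $\mathfrak{sl}_2$ in weight $n$. First let $n\ge2$, and let $\eta':1_n\to EF1_n$ be the other cup. Then $b_k=\varepsilon x^{n-1+k}\eta'$, with $b_{-1}=0$ and $b_0=1$. By the basis theorem, $\partial\eta'=(cx+c')\eta'$ with $c\in\Bbbk$ and $c'\in\Lambda$. So (13) gives
$$\partial b_k=(k+c)b_{k+1}+c'b_k.$$
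The cases $k=-1,0$ force $c=1$ and $c'=-b_1$. This is the differential of the complete symmetric functions.

For other $n$, use the bubble slides [KLMS, §4.4]. They show that the equivariant maps from $\mathrm{END}(1_n)$ and $\mathrm{END}(1_{n+2})$ to $\mathrm{END}(E1_n)/(x)$ are both isomorphisms. ∎

### 6.2. The Stošić decomposition is an equivariant filtration

For $\mathfrak{sl}_2$ and the single operator $\partial$, compatibility with the Stošić formula is due to Elias and Qi [EQ2]. We need it for all of $\mathsf D$.

**Lemma 11.** (a) *For $i\ne j$, $E_j^{(a)}F_i^{(b)}1_\lambda\cong F_i^{(b)}E_j^{(a)}1_\lambda$ equivariantly.*

(b) *For a single colour $i$, put $n=\langle i,\lambda\rangle$ and $N=n+a-b$. There are equivariant filtrations, with $0\le j\le\min(a,b)$,*

* *of $E^{(a)}F^{(b)}1_\lambda$ with sections $F^{(b-j)}E^{(a-j)}1_\lambda\otimes(\bigwedge^jV_N)^*$, if $N\ge0$;*
* *of $F^{(b)}E^{(a)}1_\lambda$ with sections $E^{(a-j)}F^{(b-j)}1_\lambda\otimes\bigwedge^jV_{-N}$, if $N\le0$.*

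*Proof.* (a) The isomorphism $\sigma$ is composed of $\eta$, $\tau$ and $\varepsilon$. The three powers of $u$ that these contribute to $g(\sigma)$ lie on the $i$-strand and cancel. So $\sigma$ is invariant. It commutes with both nilHecke actions, which gives the claim.

(b) We may work with $\mathfrak{sl}_2$ over $\mathbb Z$, where the results of [KLMS] hold and all Hom spaces are torsion-free. For a polynomial $f$, define
$$c_f:E^{(a)}F^{(b)}\to E^{(a-1)}F^{(b-1)}$$
by splitting a thin strand off each factor and joining the two by $\varepsilon f(x)$. Define $c'_f:F^{(b-1)}E^{(a-1)}\to F^{(b)}E^{(a)}$ in the same way, using $\eta$ and merges. Neither operation changes $N$.

By (8), the two vertices contribute $u^{a-1}$ and $u^{b-1}$ to the action of $g$. By (13), the cap contributes $u^{n-2b+1}$ and the cup contributes $u^{-n-2a+1}$. So $f\mapsto c_f$ is equivariant on $\mathbb Z[x](N-1)$, and $f\mapsto c'_f$ is equivariant on $\mathbb Z[x](-N-1)$.

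Iterated caps, and iterated cups, are alternating in their labels. Their Schur-polynomial form is the thick cap or cup [KLMS, §2.3]. In these terms, [KLMS, Theorems 5.6 and 5.9] say the following, after a reflection in the first case. Let $\sigma$ now denote the thick sideways crossing. For $N\ge0$, the maps $\sigma c_{f_j}\cdots c_{f_1}$ with labels in $V_N$ give an isomorphism
$$E^{(a)}F^{(b)}\xrightarrow{\ \sim\ }\bigoplus_jF^{(b-j)}E^{(a-j)}\otimes(\textstyle\bigwedge^jV_N)^*.\tag{14}$$
For $N\le0$, the maps $c'_{f_1}\cdots c'_{f_j}\sigma$ with labels in $V_{-N}$ give an isomorphism from the sum of the stated sections onto $F^{(b)}E^{(a)}$.

Next we compute $g(\sigma)$. Let $\mathbf u$ and $e_1$ refer to the strand of thickness $b$. The thick counit is the iterated cap labelled $1\wedge x\wedge\dots\wedge x^{b-1}$, so it contributes $\mathbf u^{n-b}$. By the zigzag identity, the thick unit in weight $n+2a-2b$ contributes $\mathbf u^{-n-2a+b}$. By (8), the merge and the split in the thick crossing each contribute $\mathbf u^a$. Therefore
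$$g(\sigma)=\mathbf u^{-N}\sigma\,\mathbf u^N,\qquad\partial\sigma=N(e_1\sigma-\sigma e_1).$$
In the Mackey filtration of $\mathrm{HOM}(P^{(b)}\circ P^{(a)},P^{(a)}\circ P^{(b)})$, the $j$th section from the top begins $2j^2$ degrees above the crossing. The commutator has degree 2 and vanishes in the top section. So it is a scalar multiple of $c'_1\sigma c_1$. Thus $\partial\sigma$ is a multiple of $c'_1\sigma c_1$, and is zero if $N=0$.

Let $N\ge0$. Let $G_j\subset E^{(a)}F^{(b)}$ be the common kernel of all $(j+1)$-fold caps with labels in $V_N$. This submodule is $\mathsf D$-stable. Applying (14) to $E^{(a-j-1)}F^{(b-j-1)}$ shows that $G_j$ is the sum of the summands numbered $0,\dots,j$ in (14). Hence the $j$-fold caps identify $G_j/G_{j-1}$ equivariantly with
$$G_0(E^{(a-j)}F^{(b-j)})\otimes(\textstyle\bigwedge^jV_N)^*.$$
The isomorphism $\sigma:G_0(E^{(a-j)}F^{(b-j)})\to F^{(b-j)}E^{(a-j)}$ commutes with $\partial$, because $\partial\sigma$ vanishes on $G_0$. It commutes with every $\partial^{(k)}=\partial^k/k!$ by torsion-freeness.

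For $N\le0$, filter by the images of the iterated cups. The same argument applies, since $\partial\sigma$ vanishes modulo the images of the single cups. ∎

Call a word *ordered* if it has the form $F_{P_{\mathbf i'}}E_{P_{\mathbf i}}1_\lambda$. The *length* of a word is its total thickness. The filtrations of Lemma 11 split after forgetting the action, so they give triangles in every homotopy category. By induction, every thin (or thick) word lies in the triangulated hull of the ordered thin (or thick) words of no greater length.

### 6.3. Proof of Theorem A for $\mathcal U$

Fix source and target weights. By §6.2 we may take $\mathcal P$ to consist of ordered words. The perfect category is the union, over $d$, of the thick subcategories generated by words of length at most $d$. The corresponding ordinary Grothendieck groups are direct summands of $\dot U$. So fix $d$, and let $A$ be the algebra of words of length at most $d$.

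Choose the diagram basis in triangular form $yhx$. Here $x$ consists of dotted caps and undotted through strands that do not cross each other. The diagram $y$ is the same with cups. The middle part $h$ is a dotted permutation diagram times a bubble monomial.

Let $J_s$ be the ideal of maps factoring through words of length at most $s$. It is spanned by the basis elements with at most $s$ through strands. To see this by induction on $s$, consider a product $(yhx)(y'h'x')$ through a word of length $s$. It lies in $J_{s-1}$ unless $x$ and $y'$ are identities. In that case, $hh'$ is a combination of middle parts modulo $J_{s-1}$.

Work over $A/J_{s-1}$, and let $\mathcal X$ be the ordered words of length $s$. Their trace ideal is $J=J_s/J_{s-1}$. The basis has three consequences.

First, the algebra $B$ of $\mathcal X$ is, up to equivariant Morita equivalence, a finite direct sum of algebras
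$$R(\alpha)\otimes R(\alpha')\otimes\Lambda,\qquad \operatorname{ht}\alpha+\operatorname{ht}\alpha'=s,$$
with their families of words.

Second, for a thin word $Y$, the module $JY$ is a direct sum of words of length $s$, indexed by the diagrams $y$. Passing to summands, for every word $Y$ the natural map
$$\mathcal X\otimes_B\mathrm{HOM}(\mathcal X,Y)\to JY$$
is an isomorphism.

Third, let $Y=F_{P'}E_P1_\lambda$, where $P$ and $P'$ have weights $\gamma+\alpha$ and $\gamma+\alpha'$. Let $\Omega_\gamma$ be the span of the nested cups $\eta$ of total weight $\gamma$, composed with KLR diagrams. It is stable under both KLR actions, and under $\mathsf D$ by (13). Inserting these cups between the $F$'s and the $E$'s gives an equivariant map of $B$-modules
$$\Omega_\gamma\otimes_{R(\gamma)\otimes R(\gamma)}\big(\operatorname{Res}_{\gamma,\alpha}P\otimes\operatorname{Res}_{\gamma,\alpha'}P'\big)\otimes\Lambda\longrightarrow\mathrm{HOM}(\mathcal X,Y)_{\alpha,\alpha'}.\tag{15}$$
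For thin words, the shuffle bases of the two restrictions give a basis of the source, and (15) sends it to the basis $\{yh\}$. So (15) is an isomorphism. By naturality it is also an isomorphism for thick words.

Apply Lemma 5(a) to both restrictions in (15). All twists fall on the $R(\gamma)$ factors, which are contracted with $\Omega_\gamma$. So $\mathrm{HOM}(\mathcal X,Y)$ has a finite equivariant filtration with sections
$$V\otimes(P_{\mathbf j}\boxtimes P_{\mathbf j'}\boxtimes\Lambda),$$
where $V$ is a possibly infinite-dimensional $\mathsf D$-module. Therefore $JY$ is filtered by modules $V\otimes X$ with $X\in\mathcal X$. Thus $JY\in\langle\mathcal X\rangle$ in theory $(p)$, and Lemma 2 applies.

Corollary 9 applies to $B$, by Lemma 10. Descending induction on $s$ now shows that $A$ satisfies (E) and that $\chi$ is injective on $K(A)$.

For thick words, $\chi$ is surjective onto $\dot U\otimes\mathbb O_p$ as $d$ varies. For thin words, let $\mathsf L_d$ be the span of the products $fe1_\lambda$ of restricted PBW elements, of the given weight and total length at most $d$. It is a direct summand of $\dot U\otimes\mathbb O_p$, contained in both $\dot u$ and $\chi(K(A))$. Lemma 2 and Corollary 9 bound the rank of $K(A)$ by that of $\mathsf L_d$. Hence $\chi(K(A))=\mathsf L_d$. Letting $d$ grow shows that the image of $\chi$ is contained in $\dot u$. It contains every thin monomial, so it equals $\dot u$. ∎

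## 7. Prime powers: proof of Theorem B

Let $\ell=p^r$. The category $\mathcal T_\ell$ is the triangulated hull of the thick words in $\underline{\mathcal E}_r(\mathcal U)$. It is closed under composition of 1-morphisms. The map $\chi$ is defined on it, since (E) was proved in §6.3. By §6.2, the ordered words span $K_0(\mathcal T_\ell)$. By [Th], this group embeds in the Grothendieck group of the thick closure of $\mathcal T_\ell$.

The algebra $R(\nu)$ is noetherian and has finite global dimension [Mc]. So the bounded derived category of its finitely generated $H_r$-equivariant modules is that of the Frobenius category of modules projective over $R(\nu)$. This derived category maps to the stable category $\underline{\mathcal E}_r(R(\nu))$ by [KV]. Restricting from $\mathsf D$ to $H_r$, we obtain an exact functor from $\operatorname{Perf}(R(\nu))$ of theory $(\infty)$ to $\underline{\mathcal E}_r(R(\nu))$, which preserves words.

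By (12), the operation $(P',P)\mapsto F_{P'}E_P1_\lambda$ therefore gives a well-defined surjection
$$U^-\otimes U^+\otimes\mathbb O_\ell\to K_0(\mathcal T_\ell)1_\lambda.$$
Its composite with $\chi$ is the triangular decomposition of $\dot U1_\lambda\otimes\mathbb O_\ell$, which is bijective. So $\chi$ is an isomorphism.

Put $h=p^{r-1}$ and $\delta=\partial^{(h)}$. Let $Z\subset\Bbbk[z]((p-1)h)$ be the submodule spanned by $1,z^h,\dots,z^{(p-1)h}$. Its graded dimension is $\Phi_\ell(q^2)$. Since $\delta z^{jh}=(j+1)z^{(j+1)h}$, it is free of rank one over $\Bbbk[\delta]/\delta^p$.

Let $\mathcal I$ be the thick subcategory of $\mathcal T_\ell$ generated by all $Z\otimes X$. It is a two-sided ideal. Define
$$\mathcal C_\ell=\mathcal T_\ell/\mathcal I.$$
For an equivariant simple module $L$, the space $\mathrm{HOM}(Z\otimes X,L)=Z^*\otimes\mathrm{HOM}(X,L)$ is filtered by copies of $Z^*$. So it is free over $\Bbbk[\delta]/\delta^p$. Since $H_r$ is itself free over this subalgebra, the condition defines a thick subcategory. Thus $\mathrm{HOM}(Y,L)$ is free over $\Bbbk[\delta]/\delta^p$ for every $Y\in\mathcal I$, and every coordinate of $\chi[Y]$ is divisible by $\Phi_\ell(q^2)$.

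The image of $K_0(\mathcal I)$ is therefore exactly $\Phi_\ell(q^2)K_0(\mathcal T_\ell)$. This gives the stated formula for $K_0(\mathcal C_\ell)$.

Finally, $\partial^{(\ell-1)}$ spans the socle of $H_r$ and acts nontrivially on $V_\ell$. So $V_\ell$ is free of rank one. By (1) and (6), $E_i^n1_\lambda$ and $F_i^n1_\lambda$ are contractible for $n\ge\ell$. For $n<\ell$ their classes are nonzero in both Grothendieck groups, because $\Phi_\ell(q^2)$ does not divide $[n]!$. ∎
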